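# Exponential mixing by smooth time-periodic flows in two dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the mixing of a passive scalar by two-dimensional incompressible flows that are smooth and periodic in time. In the plane, we construct one such flow that mixes exponentially all mean-zero data of positive Sobolev regularity supported in a given compact set, and we find the exact rate for smooth data. On the torus, we obtain exponential mixing of all such data that vanish on a given, arbitrarily small, open set. In a disk stirred by moving rods, we show that every pseudo-Anosov protocol is compatible with a smooth periodic flow that mixes the whole fluid exponentially. This last result rests on a new smooth model of pseudo-Anosov maps with exponential decay of correlations. The case of the torus with no exceptional set is not settled here.

## 1. Introduction

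How fast can a tracer be mixed by a planar flow that is both smooth and periodic in time? A bound on the velocity gradient allows at most exponential decay of the mixing scale [9, 15, 26], and Alberti, Crippa and Mazzucato [1] showed that this rate is attained. Their velocity field is tailored to one initial datum. It also moves to ever smaller scales, so its second derivatives are unbounded as $t\to\infty$.

They asked whether a single field can mix all data, and whether the exponential rate is compatible with uniform bounds on higher derivatives [1, §1.8]. These questions have since been answered with random flows and, in the case of the first, with periodic Lipschitz flows. We answer them with flows that are smooth and periodic, the form in which stirring is usually modeled.

**1.1. The continuity equation.** Given a smooth, divergence-free velocity field $u=u(t,x)$, we consider
$$\partial_t\rho+\operatorname{div}(u\rho)=0,\qquad \rho(0,\cdot)=\bar\rho .$$
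The solution is $\rho(t)=\bar\rho\circ X_t^{-1}$, where $X_t$ is the flow of $u$. Initial data always have integral zero.

We work on $\mathbb R^2$, on $\mathbb T^2$, or in a disk with moving rods. In the last case, $D$ is an open disk and $B_1(t),\dots,B_n(t)\subset D$ are disjoint closed disks of fixed radii. They move smoothly, and their configuration has period $1$. The fluid occupies
$$\Omega(t):=\overline D\setminus\bigcup_i\operatorname{int}B_i(t).$$
A field is *compatible* with the rods if its normal component on $\partial\Omega(t)$ equals the normal velocity of the boundary.

Such a motion is called a *protocol*. It defines a mapping class of a sphere with $n+1$ marked points, one for each boundary circle. The protocol is *pseudo-Anosov* if this class is (see §2.5).

**1.2. Functional and geometric mixing scales.** The functional mixing scale of $\rho$ is $\|\rho\|_{\dot H^{-1}}$ [20]. In $\Omega(t)$ we use the norm dual to $H^1(\Omega(t))$, denoted in the same way.

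For fixed $0<\kappa<1$, the geometric mixing scale is the infimum of the radii $\varepsilon$ such that the average of $\rho$ on every ball of radius $\varepsilon$ is at most $\kappa\|\rho\|_\infty$ in absolute value [7, 29].

We say that $u$ *mixes a class of data exponentially* if there is $c>0$ such that, for all $0<s\le1$ and all $\bar\rho\in H^s$ in that class,
$$\|\rho(t)\|_{\dot H^{-1}}\le C_s\,e^{-cst}\,\|\bar\rho\|_{H^s}\qquad\text{for } t\ge0. \tag{1.1}$$

**1.3. Main results.** The first result concerns fixed domains.

**Theorem A.**

(i) *Let $K$ be a compact subset of an open disk $D\subset\mathbb R^2$. There is a smooth, $1$-periodic, divergence-free field supported in $D$ that mixes exponentially all data supported in $K$. For every smooth nonzero such datum,*
$$\lim_{t\to\infty}\tfrac1t\log\|\rho(t)\|_{\dot H^{-1}}=-\log(3+2\sqrt2).$$

(ii) *Let $U\subset\mathbb T^2$ be a nonempty open set. There is a smooth, $1$-periodic, divergence-free field on $\mathbb T^2$ that mixes exponentially all data vanishing on $U$.*

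With rods, no restriction on the support is needed.

**Theorem B.** *For every pseudo-Anosov protocol there is a compatible, smooth, divergence-free field, periodic with an integer period, that mixes all data exponentially.*

*For three rods the period can be taken to be $1$. In that case, every smooth nonzero datum vanishing near the boundary is mixed at the exact rate $\log\lambda$, where $\lambda$ is the dilatation of the protocol.*

Theorem B follows from a statement on surface maps, whose terms are defined in Section 2.

**Theorem C.** *Let $\varphi$ be a pseudo-Anosov map of $(M,\Sigma)$ that fixes the points of $\Sigma$ and their prongs. Let $\Sigma_0\subset\Sigma$ contain all points with cone angle $\pi$. Let $N$ be the surface obtained from $M$ by replacing the points of $\Sigma_0$ with boundary circles. Then the mapping class of $\varphi$ on $N$ contains a $C^\infty$ area-preserving diffeomorphism that is exponentially mixing.*

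In particular, every pseudo-Anosov class on a closed surface of genus at least two has a power with such a representative.

**1.4. Remark.** (i) Being smooth and periodic, these fields have all their derivatives bounded uniformly in time.

(ii) In Theorem A the geometric mixing scale of bounded $H^s$ data also decays exponentially (Lemma 2.3). By density, the mixing scale of any $L^2$ datum with the stated support tends to zero.

(iii) Theorem A(ii) falls short of the well-known open problem, which asks for the same statement with $U=\emptyset$. Our flow leaves finitely many small disks in $U$ invariant, and it does not mix their contents (see §1.8).

**1.5. Past literature.**

(a) *Fields adapted to the datum.* Exponential mixing was obtained in [1] and by Yao and Zlatoš [29]. Under an $L^1$ bound on the gradient, even superexponential mixing is possible [5].

(b) *Periodic fields of limited regularity.* Elgindi and Zlatoš [11] built universal exponential mixers with Sobolev regularity. Lipschitz examples on $\mathbb T^2$ are due to Myers Hill, Sturman and Wilson [22] and to Elgindi, Liss and Mattingly [10].

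(c) *Smooth fields.* Smooth universal exponential mixers on $\mathbb T^2$ have been obtained by random constructions, which are not periodic in time [2, 4, 8]. In dimension three, Jiang and Zhang [16] recently obtained a smooth autonomous example.

(d) *Stirring with rods.* Boyland, Aref and Stremler [6] observed that a pseudo-Anosov protocol forces exponential stretching of material lines. By itself this gives no information on the mixing scale.

(e) *Smooth models.* Katok [17] and Gerber and Katok [14] smoothed the singular points of pseudo-Anosov maps by slowing the dynamics down to a neutral periodic point. Such a point excludes exponential mixing, and polynomial rates for models of this kind are proved in [24, 28].

**1.6. First construction: opening the singular points.** A pseudo-Anosov map is affine away from finitely many cone points. Near such a point it is smooth in the coordinates $(r^2/2,\theta)$, where the point appears as a circle. The circle can be kept as a boundary or filled with an invariant disk.

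This device is not new. It is the volume-preserving blow-up of Katok and Lewis [18]. On the sphere, the filled map is essentially the stochastic island of Berger and Turaev [3], which builds on Przytycki [25]. Our contribution in Theorem A is to apply it to the mixing problem, to carry it out in genus one, and to prove the decay estimates.

**1.7. Second construction: chains of saddles.** A general protocol has singular points inside the fluid, where no hole may be left. We replace each of them with a segment made of hyperbolic saddles joined by connections. Some orbits then pass two saddles instead of one. They are delayed by a time that is logarithmic in their distance from the prongs, whereas a neutral point causes a polynomial delay.

The resulting map is no longer affine. Section 3 proves that it mixes exponentially, using the implicit representation of hyperbolic branches, as in Palis and Yoccoz [23], and a theorem of Young [30].

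**1.8. Further remarks and open problems.** A smooth area-preserving map with a periodic point whose derivative has spectral radius one cannot be exponentially mixing. Indeed, for every $\epsilon>0$, the ball of radius $e^{-2\epsilon n}$ around that point stays within distance $Ce^{-\epsilon n}$ of it for $n$ periods. Testing with bump functions on these balls bounds the mixing rate by a multiple of $\epsilon$.

This is why we avoid neutral points. It also shows that no-slip boundary conditions cannot be imposed in Theorem B.

The hole in Theorem A(ii) cannot be removed by our method. By (2.2) below, a pseudo-Anosov map of the torus that is isotopic to the identity has a point of cone angle $\pi$, and the chains of Section 6 require angle at least $3\pi$. We leave two questions open.

(a) Is there a smooth time-periodic flow on $\mathbb T^2$ that mixes all data exponentially?

(b) Does Theorem B hold for some protocol that is not pseudo-Anosov?

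## 2. Preliminaries

Surfaces are connected and oriented. The letters $C$ and $c$ denote positive constants that may change from line to line.

**2.1. Exponentially mixing maps.** Let $N$ be a compact surface, possibly with boundary, with a smooth area form of total mass one. An area-preserving diffeomorphism $F$ is *exponentially mixing* if, for $n\ge0$,
$$\Big|\int f\,(g\circ F^n)-\int f\int g\Big|\le Ce^{-cn}\|f\|_{C^1}\|g\|_{C^1}. \tag{2.1}$$
If a power of $F$ has this property, then so does $F$. We write $H^{-1}(N)$ for the dual of $H^1(N)$.

**2.2. Lemma.** *If $F$ is exponentially mixing, $0<s\le1$, and $f\in H^s(N)$ has mean zero, then*
$$\|f\circ F^{-n}\|_{H^{-1}(N)}\le C_se^{-csn}\|f\|_{H^s(N)}.$$

*Proof.* Extension and mollification give a function $f_\delta$, with the same mean as $f$, such that
$$\|f-f_\delta\|_{L^2}\le C_s\delta^s\|f\|_{H^s},\qquad \|f_\delta\|_{C^1}\le C_s\delta^{-2}\|f\|_{H^s}.$$
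Do the same for $g\in H^1(N)$. By (2.1),
$$\Big|\int f\,(g\circ F^n)\Big|\le C_s\big(\delta^s+\delta+\delta^{-4}e^{-cn}\big)\|f\|_{H^s}\|g\|_{H^1}.$$
Take $\delta=e^{-cn/5}$. ∎

**2.3. Lemma.** *On $\mathbb R^2$ or $\mathbb T^2$, the geometric mixing scale of $\rho$ is at most $C_\kappa(\|\rho\|_{\dot H^{-1}}/\|\rho\|_\infty)^{1/2}$.*

*Proof.* Test $\rho$ with the radial function that equals $1$ on the ball of radius $(1-h)\varepsilon$ and decreases linearly to $0$ at radius $\varepsilon$. This bounds the average of $\rho$ on the larger ball by
$$2h\|\rho\|_\infty+Ch^{-1/2}\varepsilon^{-2}\|\rho\|_{\dot H^{-1}}.$$
Take $h=\kappa/4$. ∎

**2.4. Area-preserving isotopies.** We use the following consequences of Moser's theorem [21], whose usual proof also covers surfaces with boundary.

(i) Two area forms with the same total mass on a compact surface are related by a diffeomorphism isotopic to the identity. If the surface is closed and the forms agree near finitely many disjoint closed disks, this diffeomorphism can be taken to be the identity near those disks.

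(ii) An area-preserving diffeomorphism isotopic to the identity is the time-one map of a smooth divergence-free field, tangent to the boundary and vanishing for $t$ near $0$ and $1$. Such a field extends periodically in time.

(iii) Every compactly supported area-preserving diffeomorphism of an open disk is the time-one map of such a field with compact support. This also uses Smale's theorem [27].

We also use that homotopic orientation-preserving diffeomorphisms of a compact surface are smoothly isotopic, with the boundary left free to move [12, §1.4].

**2.5. Pseudo-Anosov maps.** Let $M$ be a closed surface and $\Sigma\subset M$ a nonempty finite set. A *flat structure* is an atlas on $M\setminus\Sigma$ with changes of chart $z\mapsto\pm z+\text{const}$, such that each $q\in\Sigma$ has a neighborhood isometric to a cone of angle $p\pi$, for an integer $p=p(q)\ge1$.

From $q$ issue $2p$ rays, alternately horizontal and vertical, called *prongs*. The quadrants between them are the *sectors*. The Gauss–Bonnet formula reads
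$$\sum_{q\in\Sigma}(2-p(q))=2\chi(M). \tag{2.2}$$

A homeomorphism $\varphi$ with $\varphi(\Sigma)=\Sigma$ is *pseudo-Anosov*, with dilatation $\lambda>1$, if in these charts it has the form
$$(\xi,\eta)\mapsto\pm(\lambda\xi,\eta/\lambda)+\text{const}.$$
We set $\mu:=\log\lambda$. A mapping class of a surface with marked points is pseudo-Anosov if it contains such a map, with $\Sigma$ consisting of the marked points and of points with $p\ge3$ [12, 13].

Two examples are needed.

(a) A hyperbolic matrix $A\in SL_2(\mathbb Z)$ acts on the *pillowcase* $\mathbb T^2/\{\pm1\}$, a sphere with four points of cone angle $\pi$. The matrix $\left(\begin{smallmatrix}5&2\\2&1\end{smallmatrix}\right)$ fixes these points and has $\lambda=3+2\sqrt2$.

(b) By Kra's theorem [19], pushing a marked point along a loop that fills the once-punctured torus gives a pseudo-Anosov class. Hence there is a pseudo-Anosov map of $\mathbb T^2$ that is isotopic to the identity once $\Sigma$ is forgotten.

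**2.6. Markov partitions.** A pseudo-Anosov map is topologically mixing and has a Markov partition [12, 13]. This is a finite cover of $M$ by flat rectangles with disjoint interiors, such that $\varphi$ maps the union of the vertical sides into itself, and $\varphi^{-1}$ does the same for the horizontal sides.

Suppose that $\varphi$ fixes the points of $\Sigma$ and their prongs. The Markov property is preserved by cutting rectangles along prongs, and by refining with images and preimages of the partition. We may therefore assume that:

- a point of $\Sigma$ can lie in a rectangle only as a corner;
- each rectangle has at most one such corner;
- some rectangle $R_*$ has none.

An *edge* from $R$ to $R'$ is a component of $\operatorname{int}R\cap\varphi^{-1}(\operatorname{int}R')$. It is a strip of full height in $R$, mapped affinely onto a strip of full width in $R'$. Since $\varphi$ is mixing, the resulting graph is strongly connected and aperiodic.

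If $R=[0,w]\times[0,h]$ has a point of $\Sigma$ at the origin, then $(0,w/\lambda)\times(0,h)$ is an edge from $R$ to itself. We call it the *loop* of $R$. All other edges are *ordinary*.

After scaling the flat metric, all sides have length between $L$ and $C_0L$. Here $L$ is as large as we wish, and $C_0$ does not depend on $L$.

## 3. Mixing analysis for a delayed map

In this section $\varphi$ fixes the points of $\Sigma$ and their prongs.

**3.1. Delayed maps.** In a sector, with coordinates $\xi,\eta\ge0$, the map $\varphi$ is the time-one map of the field $(\mu\xi,-\mu\eta)$. Its flow preserves $I:=\xi\eta$ and increases $\tau:=\frac1{2\mu}\log(\xi/\eta)$ at unit speed.

Fix a smooth nondecreasing function $\omega$ such that $\omega(\sigma)=0$ for $\sigma\le0$, $\omega(\sigma)\le\sigma$ for $\sigma\ge0$, and $\omega(\sigma)=\sigma$ for $\sigma\ge1$. Fix also a smooth $\psi\ge0$, supported in $[-1,1]$, with integral one.

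Choose any family of sectors and call them *delayed*. In these sectors set
$$\beta:=\mu^{-1}\,\omega\big(\log(1/I)\big)\,\psi(\tau),$$
and set $\beta:=0$ elsewhere. The support of $\beta$ lies in $\{\xi,\eta\le\lambda\}$.

Let $\varphi_\beta$ be the time-one map of
$$V:=\frac{(\mu\xi,-\mu\eta)}{1+\beta}$$
near $\Sigma$, and let $\varphi_\beta:=\varphi$ elsewhere. This is a homeomorphism isotopic to $\varphi$ relative to $\Sigma$, as one sees by scaling $\beta$ to zero. It is smooth off $\Sigma$ and preserves the finite measure $m:=(1+\beta)\,d\xi\,d\eta$. For large $L$, it maps each edge onto the same strip as $\varphi$, and it differs from $\varphi$ only inside loops.

For $\eta_1,\xi'>\lambda$, the time taken by $V$ to go from $(I/\eta_1,\eta_1)$ to $(\xi',I/\xi')$ is
$$\mu^{-1}\big[\log(\xi'\eta_1/I)+\omega(\log(1/I))\big]. \tag{3.1}$$
In a sector that is not delayed, read $\omega\equiv0$.

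**3.2. Assumption: smooth model.** There are a compact surface $N$ with a smooth area form, a smooth area-preserving diffeomorphism $F$ of $N$, and a continuous map $\pi:N\to M$ such that:

(i) $\pi\circ F=\varphi_\beta\circ\pi$;

(ii) $\pi^{-1}(\Sigma)$ has zero area, and $\pi$ is an area-preserving diffeomorphism from its complement onto $(M\setminus\Sigma,m)$.

**3.3. Theorem.** *Let $L$ be large enough, depending only on $\lambda$, $C_0$ and $\omega$. Under Assumption 3.2, $F$ is exponentially mixing.*

The proof takes up the rest of this section. We discard the null set of orbits that meet a side of a rectangle.

**3.4. The return map.** Let $Y_R:=R$ if $R$ has no loop, and $Y_R:=[w/\lambda,w]\times[0,h]$ otherwise. The union $Y$ of these rectangles stays away from $\Sigma$ and from the support of $\beta$.

A point of $Y$ follows an ordinary edge $e$ into a rectangle $R'$. It then follows the loop of $R'$ some number $n\ge0$ of times, and returns to $Y$. We call $\alpha=(e,n)$ its *letter* and set
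$$r(\alpha):=n+1,\qquad \varepsilon_\alpha:=\lambda^{-r(\alpha)/2}.$$
For an admissible word $v$ of letters, $[v]$ denotes the set of points of $Y$ that follow $v$.

**3.5. Lemma.** *Let $\alpha$ be a letter from $Y_R$ to $Y_{R'}$. There are smooth functions $\Xi,H$, defined for all abscissas $\xi'$ of $Y_{R'}$ and all ordinates $\eta$ of $Y_R$, such that $(\xi,\eta)$ has letter $\alpha$ and returns at $(\xi',\eta')$ exactly when*
$$\xi=\Xi(\xi',\eta),\qquad \eta'=H(\xi',\eta).$$
*If $L$ is large, then:*

(i) *$|\Xi_{\xi'}|=|H_\eta|>0$, $\ |\Xi_{\xi'}|+|\Xi_\eta|\le\varepsilon_\alpha$, and $|H_{\xi'}|+|H_\eta|\le\varepsilon_\alpha$;*

(ii) *$\nabla\Xi$, $\nabla H$ and $\log|\Xi_{\xi'}|$ are Lipschitz, uniformly in $\alpha$.*

*Proof.* The edge $e$ sends $(\xi,\eta)$ to a point $(\xi_1,\eta_1)$, where
$$\xi=\pm\xi_1/\lambda+\text{const},\qquad \eta_1=\pm\eta/\lambda+\text{const}.$$
If $R'$ has no loop, this proves the lemma.

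Otherwise $\eta_1\in[h/\lambda,h]$, because $e$ is not the loop, and $\xi'\in[w/\lambda,w]$. Put $\sigma:=\log(1/I)$. By (3.1), the orbit passes from height $\eta_1$ to abscissa $\xi'$ in time $n$ exactly when
$$\sigma+\omega(\sigma)=\mu n-\log(\xi'\eta_1). \tag{3.2}$$
This determines $I$ uniquely, and then $\xi_1=I/\eta_1$ and $\eta'=I/\xi'$. The abscissa increases along the orbit and, if $n\ge1$, equals $\xi'/\lambda\le w/\lambda$ one step before the end. So the orbit follows the loop exactly $n$ times.

Let $k:=1/(1+\omega'(\sigma))$. Differentiating (3.2) gives
$$\frac{\partial\xi_1}{\partial\xi'}=\frac{\partial\eta'}{\partial\eta_1}=\frac{kI}{\xi'\eta_1},\qquad 
\frac{\partial\xi_1}{\partial\eta_1}=\frac{(k-1)I}{\eta_1^2},\qquad 
\frac{\partial\eta'}{\partial\xi'}=\frac{(k-1)I}{\xi'^2}.$$

Where $\sigma\le0$, or if the sector is not delayed, the first expression equals $\lambda^{-n}$ and the other two vanish. Where $\sigma\ge0$, the inequality $\omega(\sigma)\le\sigma$ gives $I\le(\xi'\eta_1)^{1/2}\lambda^{-n/2}$. All three expressions are then at most $CL^{-1}\lambda^{-n/2}$ in modulus. This proves (i) for large $L$.

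Statement (ii) follows from the same formulas, since $\log I$ and $\log k$ have derivatives in $(\xi',\eta_1)$ bounded uniformly in $n$. ∎

**3.6. Orbits following a word.** An orbit that follows $v=\alpha_1\cdots\alpha_n$ visits points $(\xi_i,\eta_i)\in Y$ satisfying
$$\xi_{i-1}=\Xi_i(\xi_i,\eta_{i-1}),\qquad \eta_i=H_i(\xi_i,\eta_{i-1}).$$
By Lemma 3.5(i), this system is a contraction in the maximum norm. Hence $\eta_0$ and $\xi_n$ can be prescribed freely, and they determine the orbit.

Let $d_i$ be the distance, in the maximum norm, between the $i$-th points of two such orbits, and write $\varepsilon_i:=\varepsilon_{\alpha_i}$. The same lemma gives
$$d_i\le\max\{\varepsilon_id_{i-1},\ \varepsilon_{i+1}d_{i+1}\}\qquad\text{for }0<i<n.$$
Iterating,
$$d_i\le C\max\{\varepsilon_1\cdots\varepsilon_i,\ \varepsilon_{i+1}\cdots\varepsilon_n\}. \tag{3.3}$$
The first product can be omitted if the orbits share $\eta_0$, and the second if they share $\xi_n$.

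**3.7. Lemma.** (i) *We have $m[\alpha]\le C\varepsilon_\alpha$. If $vv'$ is admissible, then*
$$C^{-1}m[v]\,m[v']\le m[vv']\le C\,m[v]\,m[v'].$$

(ii) *Let $J(\alpha_1\cdots\alpha_n):=m[\alpha_2\cdots\alpha_n]/m[\alpha_1\cdots\alpha_n]$. If two words begin with the same $l\ge1$ letters, their values of $\log J$ differ by at most $Ce^{-cl}$.*

*Proof.* Fix $\eta_0$ and let $\xi_n$ vary. Put $g_i:=d\xi_{i-1}/d\xi_i$ and $\vartheta_i:=d\eta_i/d\xi_i$. Then $\vartheta_0=0$ and
$$g_i=\frac{\Xi_{\xi'}}{1-\Xi_\eta\vartheta_{i-1}},\qquad \vartheta_i=H_{\xi'}+H_\eta\vartheta_{i-1}g_i,$$
where the derivatives are those of the $i$-th letter. Lemma 3.5(i) gives, by induction,
$$|\vartheta_i|\le1,\qquad |g_i|\le\varepsilon_i,\qquad |\partial\vartheta_i/\partial\vartheta_{i-1}|=g_i^2\le1/\lambda.$$
Since $m$ is the flat area on $Y$,
$$m[v]=\iint\prod_{i=1}^n|g_i|\;d\xi_n\,d\eta_0 . \tag{3.4}$$

The recursion for $\vartheta_i$ is contracting. Together with (3.3) and Lemma 3.5(ii), this gives the following estimate.

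$(*)$ Suppose that two orbits, possibly following different words, have the same letters from $l_-$ places before a given position to $l_+$ places after it. Then their values of $\log|g|$ at that position differ by at most $C(e^{-cl_-}+e^{-cl_+})$. The first term is absent if the agreement reaches the start of both words and the initial ordinates coincide. The second is absent if it reaches the end of both words and the final abscissas coincide.

Summing $(*)$ over positions shows that the product in (3.4) is constant up to a bounded factor. It also shows that this product is multiplicative under concatenation, up to a bounded factor. This proves (i), and also (ii) for bounded $l$.

For larger $l$, split the product in (3.4) into a *head*, with $i\le l/2$, and a *tail*, with $i>l/2$. Split the product for $\alpha_2\cdots\alpha_n$ at the same letter. By $(*)$, up to factors $1+O(e^{-cl})$:

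- each head depends only on the initial ordinate and on $\alpha_1,\dots,\alpha_l$;
- the two tails are one and the same function of $\xi_n$.

The integrals in $\xi_n$ therefore cancel in the quotient $J$. What remains depends only on $\alpha_1,\dots,\alpha_l$. ∎

We now use the following form of Young's theorem [30, Theorem 3]. Consider a shift-invariant probability on one-sided sequences over a countable alphabet. Write $\operatorname{sep}(x,y)$ for the length of the common initial segment of $x$ and $y$. Assume that the shift maps each one-symbol cylinder onto the whole space, with a positive Jacobian $J$ such that
$$|\log J(x)-\log J(y)|\le Ce^{-c\operatorname{sep}(x,y)}\qquad\text{whenever }\operatorname{sep}(x,y)\ge1.$$

Build a tower whose height depends on the first symbol, has an exponential tail, and has values with greatest common divisor one. Then, on this tower, the correlation between a function Lipschitz for $e^{-c\operatorname{sep}}$ and a later bounded function decays exponentially. The constant is proportional to the product of the two norms.

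**3.8. Lemma.** *Normalize $m$ to have mass one. If $f$ and $g$ are bounded and depend only on the edges followed at times $-k,\dots,k$, then*
$$\Big|\int f\,(g\circ\varphi_\beta^n)\,dm-\int f\,dm\int g\,dm\Big|\le Ce^{Ck-cn}\|f\|_\infty\|g\|_\infty .$$

*Proof.* Code the points of $R_*$ by their successive first-return words to $R_*$. These words can be concatenated freely.

By Lemma 3.7(ii), the quotients $J$ converge uniformly to the Jacobian of the shift by one letter. Multiplying these Jacobians along the first return word, and summing a geometric series, gives the Jacobian condition above.

Next we bound the return time. By Lemma 3.7(i), given any initial word:

- the length $r$ of the next letter has a uniformly bounded exponential moment;
- the probability of reaching $R_*$ within a fixed number of letters is bounded below.

So for small $\delta>0$, two events have probability at most $Ce^{-cn}$: that the return takes more than $\delta n$ letters, and that the first $\lceil\delta n\rceil$ letters have total length more than $n$. The return time thus has an exponential tail. Its values have greatest common divisor one, because the graph is aperiodic.

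The same argument shows that almost every orbit meets $R_*$. Hence the tower is a factor of $(M,\varphi_\beta,m)$.

The functions $f\circ\varphi_\beta^k$ and $g\circ\varphi_\beta^k$ depend only on the first $2k+1$ edges, so they are functions on the tower. The first takes equal values at points with $\operatorname{sep}>2k+1$. Its Lipschitz norm is therefore at most $Ce^{Ck}\|f\|_\infty$, and Young's theorem applies. ∎

*Proof of Theorem 3.3.* Partition $N$, modulo null sets, according to the edges followed at times $-k,\dots,k$. Fix a small $\epsilon>0$. Call a cell *good* if its orbits visit $Y$ during each of the intervals
$$[-k,-k+\epsilon k],\qquad[-\epsilon k,0],\qquad[k-\epsilon k,k].$$
The measure of the points that avoid $Y$ during $l$ consecutive steps is at most $\sum_{r(\alpha)>l}r(\alpha)\,m[\alpha]\le Ce^{-cl}$. So the other cells have total area at most $Ce^{-c\epsilon k}$.

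Take two points of a good cell. By (3.3), their flat distance at the visit in $[-\epsilon k,0]$ is at most $C\lambda^{-(1-2\epsilon)k/2}$. The map $\pi^{-1}$ is Lipschitz on each $Y_R$, and $F$ is Lipschitz on $N$. Hence the diameter of the cell in $N$ is at most
$$C\operatorname{Lip}(F)^{\epsilon k}\,\lambda^{-(1-2\epsilon)k/2},$$
which is at most $Ce^{-ck}$ if $\epsilon$ is small.

It follows that any $f\in C^1(N)$ differs in $L^1$ from its cell averages by at most $Ce^{-ck}\|f\|_{C^1}$. Apply Lemma 3.8 to the cell averages of $f$ and $g$, with $k$ a small multiple of $n$. This gives (2.1). ∎

## 4. First geometric construction

**4.1. Opening a point.** Near $q\in\Sigma$ take polar coordinates $(r,\theta)$, with $\theta\in\mathbb R/p\pi\mathbb Z$ measured from a horizontal prong, and put $a:=r^2/2$. To *open* $q$ means to replace it with the circle $\{a=0\}$ and to use $(a,\theta)$ as smooth coordinates.

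The area form becomes $da\wedge d\theta$. The field $(\mu\xi,-\mu\eta)$ becomes
$$\dot a=2\mu a\cos2\theta,\qquad \dot\theta=-\mu\sin2\theta, \tag{4.1}$$
which is the Hamiltonian field of $\mu a\sin2\theta$. Both are smooth up to the circle, and the field is tangent to it.

**4.2. Proposition.** *Let $\varphi$ be any pseudo-Anosov map, and let $N$ be obtained by opening all points of $\Sigma$. Then $\varphi$ extends to a smooth, area-preserving, exponentially mixing diffeomorphism $F$ of $N$.*

*Proof.* From a neighborhood of $q$ to a neighborhood of $\varphi(q)$, the map is the time-one map of (4.1), followed by a shift of $\theta$ by a multiple of $\pi$. So it extends smoothly.

Some power of $\varphi$ fixes all points of $\Sigma$ and all prongs. The corresponding power of $F$ satisfies Assumption 3.2 with $\beta=0$, and Theorem 3.3 applies. ∎

**4.3. Proposition.** *Assume moreover that $\varphi$ fixes the points of $\Sigma$ and their prongs. For every $\epsilon>0$, one can attach to each boundary circle of $N$ a disk of area $p\pi\epsilon$, so that $F$ extends to a smooth area-preserving diffeomorphism of the resulting closed surface $M_\epsilon$.*

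*The extension is the identity near the centers of the disks. It is isotopic to the identity if $\varphi$ is.*

*Proof.* Extend the coordinate $a$ to $[-\epsilon,0]$ and collapse the circle $\{a=-\epsilon\}$ to a point. In the polar coordinates $\big(\sqrt{p(a+\epsilon)},\,2\theta/p\big)$, this gives a round disk on which $da\wedge d\theta$ is the Euclidean area.

Let $\chi$ be smooth, equal to $1$ for $a\ge-\epsilon/3$ and to $0$ for $a\le-2\epsilon/3$. On the disk, define $F$ as the time-one map of the Hamiltonian $\mu\,\chi(a)\,a\sin2\theta$. Its field agrees with (4.1) near $\{a=0\}$, so the extension is smooth.

Collapsing the disks is a homotopy equivalence $M_\epsilon\to M$ that intertwines $F$ and $\varphi$. If $\varphi$ is homotopic to the identity, then so is $F$, and §2.4 applies. ∎

## 5. First example: the plane and the torus

**5.1. Placing the holes.** Let $S$ be a closed surface with an area form, diffeomorphic to $M$, and let $U\subset S$ be nonempty and open. Multiply the area of $M_\epsilon$ by a constant so that the total areas agree. This constant stays bounded as $\epsilon\to0$.

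The sets $\{-\epsilon\le a\le\epsilon\}$ are round disks whose areas tend to zero. For small $\epsilon$, they can be embedded disjointly in $U$ by maps preserving area and orientation. We may prescribe the image of one of the centers.

Orientation-preserving embeddings of a finite union of disks in a connected surface are ambient isotopic. So these embeddings extend to a diffeomorphism $M_\epsilon\to S$. By §2.4(i), we can make it area-preserving without changing it near the disks.

We may therefore regard $F$ as a diffeomorphism of $S$, and $N$ as an invariant subsurface whose interior contains $S\setminus U$.

**5.2. Proof of (1.1) on the torus.** Take $S=\mathbb T^2$, and let $\varphi$ be a power of the map in §2.5(b) that fixes all points of $\Sigma$ and all prongs. By Proposition 4.3 and §2.4(ii), $F$ is the time-one map of a smooth, $1$-periodic, divergence-free field.

If $\bar\rho$ vanishes on $U$, then $\rho(n)=\bar\rho\circ F^{-n}$ is supported in $N$ and has mean zero there. For a test function $g$, Poincaré's inequality on the connected surface $N$ bounds the $H^1(N)$ norm of $g$, minus its mean, by $C\|\nabla g\|_{L^2}$. Hence
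$$\|\rho(n)\|_{\dot H^{-1}}\le C\|\rho(n)\|_{H^{-1}(N)}. \tag{5.1}$$
Proposition 4.2 and Lemma 2.2 now give (1.1) at integer times.

The maps $X_t$, for $0\le t\le1$, are area-preserving and uniformly bi-Lipschitz. So the norms of $\rho(n+t)$ and $\rho(n)$ are comparable. This proves Theorem A(ii). ∎

**5.3. Proof of (1.1) in the plane.** Collapse $\partial D$ to a point $\infty$. If $D$ has center $0$ and radius $R$, use $\big(\sqrt{R^2-|x|^2},-\arg x\big)$ as polar coordinates near $\infty$. This gives a sphere $S$ to which the Euclidean area form extends smoothly.

Let $\varphi$ be the pillowcase map of $\left(\begin{smallmatrix}5&2\\2&1\end{smallmatrix}\right)$. Apply §5.1 with $U=S\setminus K$, placing the center of one disk at $\infty$. Then $F$ is a compactly supported diffeomorphism of $D$, and §2.4(iii) provides the velocity field. The rest of the argument is as in §5.2. ∎

The next result completes the proof of Theorem A(i).

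**5.4. Proposition.** *Let $(N,F)$ be the opened pillowcase map of a hyperbolic matrix $A$. Let $f\ne0$ be smooth, of mean zero, and vanishing near $\partial N$. Then*
$$c\,\lambda^{-n}\le\|f\circ F^{-n}\|_{H^{-1}(N)}\le C\,(1+n)^{1/2}\lambda^{-n},$$
*with constants depending on $f$. The lower bound is attained by test functions vanishing near $\partial N$.*

*Proof.* Lift $f$ to a smooth even function on $\mathbb T^2$. We may replace $A$ by $-A$, and so assume its eigenvalues are positive.

The stable direction $e$ has quadratic irrational slope, so $|k\cdot e|\ge c/|k|$ for all nonzero $k\in\mathbb Z^2$. By Fourier series, $f=\partial_eG$ with $G$ smooth. Thus
$$f_n:=f\circ A^{-n}=\lambda^{-n}\,\partial_e(G\circ A^{-n}).$$

Let $r$ be the flat distance to the cone points. For $g\in H^1(N)$, the coordinates of §4.1 show that the flat gradient of $g$ is at most $Cr^{-1}|\nabla g|$.

Let $\zeta$ vanish for $r\le\lambda^{-n}$ and equal $1$ for $r\ge2\lambda^{-n}$, with flat gradient at most $C\lambda^n$. Integration by parts and the Cauchy–Schwarz inequality give
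$$\Big|\int f_n\,g\,\zeta\Big|\le C\lambda^{-n}\|g\|_{H^1(N)}\Big(1+\int_{r>\lambda^{-n}}r^{-2}\Big)^{1/2}\le C(1+n)^{1/2}\lambda^{-n}\|g\|_{H^1(N)}.$$
The function $1-\zeta$ is supported on a set of area at most $C\lambda^{-2n}$, so
$$\Big|\int f_n\,g\,(1-\zeta)\Big|\le C\lambda^{-n}\|g\|_{L^2}.$$
This proves the upper bound.

For the lower bound, fix a smooth even $\zeta_0\ge0$, not identically zero, that vanishes near the cone points. Then $g_n:=\zeta_0f_n$ satisfies $\|g_n\|_{H^1(N)}\le C\lambda^n$. Since $A$ is mixing,
$$\int f_ng_n\to\int\zeta_0\int f^2>0.$$
This gives the bound for large $n$, and for bounded $n$ it holds because $f\neq0$. ∎

In the plane, the upper bound passes to $\dot H^{-1}$ by (5.1). The lower bound passes to it by extending the test functions by zero.

## 6. Second geometric construction

We now remove a point with $p\ge3$ without opening a hole.

**6.1. A chain of saddles.** Choose a smooth function $P$ on $\mathbb R$ that vanishes exactly at $1,\dots,p-1$ and has the following properties:

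(a) $|P(x)|=\mu|x-j|$ for $|x-j|\le1/3$ and $j=1,\dots,p-1$;

(b) the same formula holds for $x\le1$ with $j=1$, and for $x\ge p-1$ with $j=p-1$;

(c) $\displaystyle\int_{j+1/3}^{j+2/3}\frac{dx}{|P(x)|}=\frac2\mu\log3$ for $j=1,\dots,p-2$.

Consider on $\mathbb R^2$ the divergence-free field
$$Z(x,y):=\big(P(x),\,-P'(x)\,y\big).$$
It preserves $I:=|yP(x)|/\mu$. Its zeros are the saddles $(j,0)$, which are joined by connections forming the segment $T:=[1,p-1]\times\{0\}$.

The set $\{I=0\}$ consists of $T$ and of $2p$ rays: two horizontal ones, and two vertical ones at each saddle. In cyclic order, the rays are alternately incoming and outgoing. Near each ray, $Z$ is isometric to the linear field $(\mu\xi,-\mu\eta)$ near a prong.

The complement of $\{I=0\}$ consists of four quadrants, where $Z$ is linear, and $2p-4$ half-strips. Consider a half-strip, with $j$ the source and $j'$ the sink of $P$ at its two ends. We use the coordinates
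$$(\xi,\eta)=(|x-j|,|y|)\ \text{ near the incoming ray},\qquad (\xi,\eta)=(|y|,|x-j'|)\ \text{ near the outgoing ray}.$$
In both cases $I=\xi\eta$.

Fix $\ell:=2\lambda$. For small $I$, properties (a) and (c) show that the time needed to pass from $\{\eta=\ell\}$ to $\{\xi=\ell\}$ is
$$\frac2\mu\log\frac{\ell}{3I}+\frac2\mu\log3=\frac2\mu\log\frac\ell I. \tag{6.1}$$

Let $q\in\Sigma$ have cone angle $p\pi$. Match its prongs with the rays in cyclic order, sending vertical prongs to incoming rays. Declare a sector at $q$ to be *delayed* if it corresponds to a half-strip.

**6.2. Lemma.** *There are neighborhoods $W$ of $q$ and $W'$ of $T$, and a diffeomorphism*
$$\Theta:W\setminus\{q\}\to W'\setminus T,$$
*that carries $V$ to $Z$ and $m$ to the Euclidean area. Moreover, $\Theta(z)$ approaches $T$ if and only if $z\to q$.*

*Proof.* Let $W$ be given in each sector by $\xi<\ell$, $\eta<\ell$ and $\xi\eta<I_1$, with $I_1$ small. Let $W'$ be the corresponding region
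$$\{\,|y|<\ell,\ \ 1-\ell<x<p-1+\ell,\ \ I<I_1\,\}.$$
On the prongs, and on the sectors that are not delayed, let $\Theta$ be the obvious isometry.

In a delayed sector, identify the entry sections $\{\eta=\ell\}$ through the coordinates above. Extend the identification by following the flows of $V$ and $Z$ for equal times.

For $I\le1/e$, the transit time (3.1) equals $\mu^{-1}[\log(\ell^2/I)+\log(1/I)]$, which coincides with (6.1). So $\Theta$ maps the sector onto the corresponding part of the half-strip. It also identifies the exit sections $\{\xi=\ell\}$ through their coordinates.

Consider points close to a given point of a vertical prong. They are reached from the entry section without meeting the support of $\beta$, and their images stay where $Z$ is linear. So $\Theta$ is the isometry there. The same holds near horizontal prongs, arguing backward from the exit section. Hence $\Theta$ is smooth across the prongs.

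If $t$ denotes time along orbits, both area forms equal $\mu\,|dI\wedge dt|$. So $\Theta$ preserves area.

Finally, $z\to q$ means that the times from the entry section and to the exit section both tend to infinity. The same condition characterizes convergence to $T$. ∎

**6.3. Proof of Theorem C.** Scale the flat metric so that Theorem 3.3 applies and $L>\ell$. Open the points of $\Sigma_0$, without delaying their sectors. At points outside $\Sigma_0$ with $p=2$, the flat structure and $\varphi$ are already smooth.

At every remaining point $q$ we have $p\ge3$. Delay the sectors specified in §6.1, remove $q$, and glue in $W'$ by means of $\Theta$. By Lemma 6.2, the result is a compact smooth surface $N$ with a smooth area form.

The map $\varphi_\beta$ extends to $N$. Near the boundary, the extension is the time-one map of (4.1). Near each segment $T$, it is the time-one map of $Z$. Thus the extension $F$ is a smooth area-preserving diffeomorphism.

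Let $\pi:N\to M$ collapse each boundary circle and each segment to the corresponding point of $\Sigma$. Assumption 3.2 holds, so $F$ is exponentially mixing by Theorem 3.3.

Collapsing arcs changes neither the surface nor its mapping classes, and $\varphi_\beta$ is isotopic to $\varphi$ relative to $\Sigma$. Hence $F$ lies in the class of $\varphi$. ∎

## 7. Second example: stirring with rods

**7.1. A reference flow.** Near each rod, take the stream function of its translation velocity. Cut it off with a fixed radial profile, so that the supports are disjoint and contained in $D$. The sum defines a smooth, $1$-periodic, divergence-free field $v$ compatible with the rods.

The flow $\Psi_t$ of $v$ maps $\Omega(0)$ onto $\Omega(t)$. The mapping class of the protocol is that of $\Psi_1$, with the boundary free to move.

**7.2. Proof of Theorem B.** Let $\varphi$ be the pseudo-Anosov representative of the protocol, and let $\Sigma_0$ be the set of the $n+1$ marked points. Choose $k\ge1$ such that $\varphi^k$ fixes all points of $\Sigma$ and all prongs. Let $(N,F)$ be given by Theorem C for $\varphi^k$.

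There is a diffeomorphism $N\to\Omega(0)$ under which $F$ is isotopic to $\Psi_k$. After scaling the area of $N$, we can take it to be area-preserving by §2.4(i). We identify $N$ with $\Omega(0)$ in this way.

The map $\Psi_k^{-1}\circ F$ is area-preserving and isotopic to the identity. By §2.4(ii), it is the endpoint of an area-preserving isotopy $\Phi_t$ of $\Omega(0)$, for $0\le t\le k$, that starts at the identity and is constant near both endpoints.

Let $u$ be the velocity field of
$$X_t:=\Psi_t\circ\Phi_t.$$
It is smooth and divergence-free. It is compatible with the rods because $X_t(\Omega(0))=\Omega(t)$. It equals $v$ for $t$ near $0$ and $k$, so it extends to a smooth $k$-periodic field.

Since $X_k=F$, Lemma 2.2 gives (1.1) at multiples of $k$. The intermediate times follow as in §5.2.

Now let $n=3$. By (2.2), we have $\sum(2-p(q))=4$. Each of the four marked points contributes at most $1$, and every other point of $\Sigma$ contributes at most $-1$. So the four marked points have $p=1$, and there are no others.

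We may then use Proposition 4.2 for $\varphi$ itself in place of Theorem C, which gives period $1$.

The double cover of $M$ branched at the four points is a flat torus, and $\varphi$ lifts to an affine hyperbolic map of it. This lift fixes the point over the outer boundary, so it is linear when that point is taken as the origin. Proposition 5.4 therefore applies and gives the exact rate. ∎
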